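# Approximation Schemes for Minimum Bisection and $k$-MST in Planar Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We study cut and network design problems in edge-weighted planar graphs that have a hard counting constraint. Our main result is a deterministic polynomial-time approximation scheme (PTAS) for Minimum Bisection in which both sides have exactly the required size. Earlier algorithms either lose a factor $O(\log n)$ or violate the balance. The same method gives a PTAS for $k$-MST, for $k$-TSP and for red-blue separation in planar graphs.

All results follow from one structure theorem. It decomposes a planar graph into regions from a family of polynomial size, and it patches the solution along shortest paths whose total length is a small fraction of the solution's own length. No spanner is needed.

## 1 Introduction

Suppose that a road map has to be shared between two processors. Each must receive exactly half of the junctions, and we pay for every road that joins the two halves.

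In the dual graph, such a partition is a system of noncrossing closed curves. Dross, Fleszar, Węgrzycki and Zych-Pawlewicz [9] approximate problems about noncrossing curves by *patching*. Curves that cross a segment many times are rerouted next to it, at a cost proportional to its length, so that few crossings remain and every point stays on its side. They also transfer this idea to planar graphs by patching along separator paths. The transfer works for unweighted graphs in which the solution visits every vertex, because the separators are then short compared with the optimum.

A minimum bisection can be far cheaper than the graph, and we do not know where it lies. We show how to choose the patching paths so that they are short compared with the solution itself. Since patching moves nothing from one side to the other, the balance is kept exactly.

**Minimum Bisection.** The input is a graph with nonnegative edge costs. The task is to split its vertices into two halves so that the edges between them have minimum total cost. In general graphs, Räcke [21] gave an $O(\log n)$-approximation, and Khot [15] ruled out a PTAS unless NP has randomized subexponential algorithms.

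For planar graphs, the question of exact complexity goes back at least to Papadimitriou and Sideri [19]. Feige and Krauthgamer [11] obtained the ratio $O(\log n)$. Better ratios need slack in the balance. Garg, Saran and Vazirani [14] gave a $2$-approximation when each side only has to contain a third of the weight. Fox, Klein and Mozes [12] gave a bicriteria scheme, which has cost at most $(1+\varepsilon)\mathrm{OPT}$ but may put a $(\frac12+\varepsilon)$-fraction of the weight on one side. To our knowledge, not even a constant ratio was known under exact balance.

**Theorem 1.1 (Bisection).** *Fix $q\ge2$. We are given an $n$-vertex planar graph with nonnegative edge costs and nonnegative integer vertex weights of total $W$. We are also given targets $W_1,\dots,W_q$ such that some partition into $q$ parts has these weights. In deterministic time $(n/\varepsilon)^{O(1/\varepsilon)}(W+1)^{O(1)}$, one can find a partition with exactly these weights whose cost is at most $1+\varepsilon$ times the minimum.*

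*In particular, Minimum Bisection in planar graphs admits a PTAS.*

The pseudopolynomial dependence on $W$ is unavoidable unless P = NP, because deciding feasibility contains the Partition problem.

**Trees and Tours on $k$ Vertices.** The $k$-MST problem asks for a shortest tree with $k$ vertices. The $k$-TSP problem asks for a shortest closed walk through at least $k$ distinct vertices. Both have a $2$-approximation in general graphs [13] and a PTAS in the Euclidean plane [1, 18]. For planar graphs, the best result on $k$-MST that we know is the quasi-polynomial scheme of Cohen-Addad [7].

**Theorem 1.2.** *In planar graphs with nonnegative edge lengths, $k$-MST and $k$-TSP admit deterministic $(1+\varepsilon)$-approximations in time $(n/\varepsilon)^{O(1/\varepsilon)}$.*

**Red-Blue Separation.** Here some faces of a connected simple plane graph are red and some are blue. We want a shortest closed walk that is crossed an odd number of times by every generic curve from a red face to a blue face. For points in the Euclidean plane, approximation schemes are known [2, 9]. For plane graphs, Biedl et al. [5] give an exact algorithm that is exponential in the number of faces to be enclosed.

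**Theorem 1.3.** *In plane graphs with nonnegative edge lengths, red-blue separation admits a deterministic $(1+\varepsilon)$-approximation in time $(n/\varepsilon)^{O(1/\varepsilon)}$.*

**More Related Work.** Most approximation schemes for planar network design first build a *spanner*, a subgraph of length $O_\varepsilon(\mathrm{OPT})$ that contains a near-optimal solution [3, 6, 17]. They then apply a form of Baker's layering [4]. Our problems resist this approach, because very different parts of the graph may hold competitive solutions. Cohen-Addad, Gupta, Klein and Li [8] patch dual cycles along shortest paths to get a quasi-polynomial $(2+\varepsilon)$-approximation for planar sparsest cut.

**Overview of the Paper.** Section 2 explains the ideas, Section 3 fixes the setting, and Section 4 gives the patching procedure. Section 5 proves the structure theorem and Theorem 1.1. Section 6 proves Theorems 1.2 and 1.3.

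## 2 Our Techniques

Regard the distance from a root as a height. There are two natural ways to cut the graph.

A *vertical* cut follows a shortest path towards the root. It may meet the solution very often, but we can patch along it by paying its length. A *horizontal* cut follows a level curve of the height through the faces. We cannot patch along it, so we use it only if it meets the solution at most $m=O(1/\varepsilon)$ times. Either kind of cut is essentially determined by its endpoints.

As in sparsity-sensitive patching [9, 16], the local density of the solution decides where we pay. Consider a point inside the current region. If its level curve reaches the boundary after fewer than $m$ crossings, the point is *exposed*. Otherwise it is *dark*. A vertical cut through a dark point exposes about $m$ crossings that were hidden before. A crossing is exposed only once, so all vertical cuts through dark points have total length $O(\mathrm{OPT}/m)$. This charging is modeled on Mitchell's guillotine subdivisions [18]. His argument patches in both coordinate directions, whereas we can patch in only one.

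> **Our Insight:** From any point, descend while it is dark, and then leave along a level curve. This route to the boundary has constant description size, and all of its patching cost can be charged to the solution.

Three such routes split a region into parts whose boundaries again have constant description size. We find the routes with Sperner's lemma, as in the tripod decomposition of Dujmović et al. [10], which builds on work of Pilipczuk and Siebertz [20]. A level curve that closes up after few crossings offers no way out, so we split off the disk that it bounds as a whole.

The decomposition depends on the unknown optimum. However, all its regions belong to one family of polynomial size, so dynamic programming can search over all such decompositions.

## 3 Preliminaries

We assume $0<\varepsilon\le1$ and count arithmetic operations on input lengths at unit cost.

**Perturbation.** Each of our problems will be phrased on a simple 2-connected plane graph $\Gamma$ with $\mu$ edges and lengths $w(e)\in[0,\infty]$. A solution uses each edge at most twice, and its cost is its total length.

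Guess the largest length $w^*$ of an edge in an optimum solution, so that $w^*\le\mathrm{OPT}$. Put $\delta=\varepsilon w^*/\mu$. Give each edge with $w(e)\le w^*$ the new length $\lfloor w(e)/\delta\rfloor+1$, or $1$ if $w^*=0$. The optimum solution then has new cost at most $U=2\mu(\lfloor\mu/\varepsilon\rfloor+1)$. Give every other edge the new length $2U+1$.

A $(1+\varepsilon)$-approximation for the new lengths avoids the edges of length $2U+1$. Its original cost is $0$ if $w^*=0$, and otherwise at most
$$\delta(1+\varepsilon)(\mathrm{OPT}/\delta+2\mu)\le(1+\varepsilon)(1+2\varepsilon)\mathrm{OPT}.$$
After rescaling $\varepsilon$, it therefore suffices to work with the new lengths. Replace every edge by a path with that many unit edges. The resulting graph $G$ is simple, plane and 2-connected, and has $(\mu/\varepsilon)^{O(1)}$ vertices. We call its vertices *nodes*.

**Heights and Cells.** Fix a root node $\rho$ and a breadth-first search tree $T$. The *height* of a node is its distance from $\rho$. The *tree edge* of a node $v\ne\rho$ joins $v$ to its parent in $T$.

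Every face of $G$ is bounded by a cycle. While some face has at least four nodes, cut off a highest node of that face by a chord between its two neighbors on the face. The heights of these neighbors differ by at most one. We obtain a plane multigraph $\hat G$ in which every face has three distinct nodes and adjacent nodes differ in height by at most one.

Let $H$ be the barycentric subdivision of $\hat G$. Its vertices are the nodes, a *midpoint* on each edge of $\hat G$, and a *center* in each face of $\hat G$. Each center is joined to the three nodes and three midpoints of its face. Thus $H$ is a simple triangulation, with $N=O(|V(G)|)$ vertices. We call its faces *cells* and draw it so that $\rho$ lies on the outer cell.

An edge of $H$ is *real* if it is half of an edge of $G$, and *virtual* otherwise. For $X\subseteq E(G)$, let $H[X]$ be the subgraph formed by the halves of the edges in $X$.

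**Lemma 3.1 (Contours).** *There is a family of vertex-disjoint cycles in $H$, called contours, with the following properties.*

1. *Contours use only virtual edges and contain no node. The midpoint of every tree edge lies on a contour.*
2. *All edges of $\hat G$ whose midpoints lie on a given contour join the same two consecutive heights.*
3. *The upper ends of these edges lie inside the contour, and their lower ends lie outside.*

*Proof.* Call an edge of $\hat G$ *steep* if its ends have different heights. The heights on a face of $\hat G$ take at most two values, so the face has zero or two steep edges. If it has two, select the edges of $H$ from its center to their midpoints. Every vertex of $H$ meets zero or two selected edges. Hence the selected edges form disjoint cycles, and these satisfy (1).

The two steep edges of a face join the same two heights, and their lower ends lie on the same side of the contour. Going around the contour proves (2). It also shows that all lower ends lie on one side and all upper ends on the other. By (2), the tree path from a lower end to $\rho$ does not meet the contour. Since $\rho$ is outside, (3) follows. ∎

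**Regions.** A *region* $R$ is a closed disk bounded by a cycle $\partial R$ of $H$. Let $R_0$ be the region formed by all cells except the outer one. Note that $\rho$ is not interior to any region.

A *split* of $R$ is a set of two to four regions with disjoint interiors and union $R$. A *hierarchy* is a rooted tree of regions in which the root is $R_0$, the leaves are cells, and the children of every other region split it.

A *piece* is a single edge of $H$, a path in $H[E(T)]$, or a subpath of a contour. A region is *simple* if its boundary is a concatenation of at most 27 pieces. Two vertices are the ends of at most four pieces. Hence there are $N^{O(1)}$ simple regions, and we can list them in polynomial time.

**Markings.** We treat all our problems in one language. Fix a number $q$ of labels and a price $\kappa\in\{1,2\}$.

**Definition 3.2.** A *marking* is a triple $(\lambda,Y,S)$, where

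- $\lambda$ gives every cell a label in $\{1,\dots,q\}$,
- $Y$ is a subgraph of $H$ that contains $\rho$ and no virtual edge, and
- $S\subseteq E(Y)$ is a set of *starred* edges.

We require that an unstarred edge of $H$ belongs to $Y$ if and only if its two cells have different labels. The *cost* is $\kappa|S|+|E(Y)\setminus S|$. The marking is *whole* if $Y=H[X]\cup\{\rho\}$ for some $X\subseteq E(G)$.

Labels agree across virtual edges, so $\lambda$ is constant on every face of $G$. A starred edge is paid for whatever the labels on its two sides are.

> **Marking Problem.**
> **Input:** Nonnegative integer weights of total $W$ on the inner cells, targets $W_1,\dots,W_q$, prescribed labels for some cells, a set of terminal nodes, and an integer $k$.
> **Task:** Find a cheap *feasible* marking. This means that the cells with label $a$ weigh exactly $W_a$ for each $a$, the prescribed labels are respected, and $Y$ contains at least $k$ terminals. In the *connected variant*, $Y$ must also be connected.

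## 4 Patching Procedure

The next lemma is our counterpart of the patching lemmas in [1, 2, 9]. It makes the solution look uniform along chosen paths without changing any label. It is simpler than the version in [9], because at most one graph has to stay connected.

**Lemma 4.1 (Patching).** *Let $(\lambda,Y,S)$ be a feasible marking and let $Z\subseteq E(G)$. There is a feasible marking $(\lambda,Y',S')$ with $Y\subseteq Y'\subseteq Y\cup H[Z]$ whose cost is larger by at most $2\kappa|Z|$. Moreover, every path $P$ in $H[Z]$ satisfies one of the following:*

- *all edges of $P$ are starred, or*
- *$P$ is vertex-disjoint from $Y'$, and all cells that touch $P$ have the same label.*

*Proof.* Let $Y'$ be the union of those components of $Y\cup H[Z]$ that meet $Y$. Obtain $S'$ from $S$ by adding all edges of $H[Z]$ that lie in $Y'$. An edge outside $S'$ lies in $Y'$ exactly if it lies in $Y$, so this is a marking. The cost grows by at most $\kappa$ for each of the $2|Z|$ edges of $H[Z]$.

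The labels are unchanged, no terminal is lost, and $Y'$ is connected if $Y$ is. Hence the marking is feasible.

A path $P$ in $H[Z]$ lies in one component of $Y\cup H[Z]$. If that component is part of $Y'$, all edges of $P$ are starred. Otherwise no edge incident with a vertex of $P$ belongs to $Y$, and the labels agree across all these edges. ∎

## 5 Minimum Bisection

### 5.1 Our Structure Theorem

**Theorem 5.1 (Structure Theorem).** *For every $X\subseteq E(G)$ and every integer $m\ge1$, there are a set $Z\subseteq E(T)$ with $|Z|\le3|X|/m$ and a hierarchy with the following property. The boundary of every region is a concatenation of at most 27 pieces, each of which is*

- **(a)** *a single edge,*
- **(b)** *a path in $H[Z]$, or*
- **(c)** *a subpath of a contour whose inner vertices include at most $m$ midpoints of edges in $X$ and no midpoint of an edge in $Z$.*

We build the hierarchy from the top down and *buy* edges for $Z$ along the way. Call the midpoints of edges in $X$ *crossings*. We maintain the stated form of the boundaries, except for the condition on $Z$ in (c), which we verify at the end. A subpath of a piece of any of the three types has the same type. The boundary of $R_0$ consists of three single edges.

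Let $R$ be a region of the required form that is not a cell. We describe how to split it.

**Runs and Hills.** Restrict each contour to the vertices interior to $R$. The resulting components are the *runs* of $R$. A run is a path or an entire contour. Let $c(\alpha)$ be the number of crossings on a run $\alpha$.

Suppose that a run is a path $x_1,\dots,x_t$. The contour continues from each of its two ends to a vertex of $\partial R$. We classify its vertices as follows.

- $x_i$ is *left-exposed* if $x_1,\dots,x_{i-1}$ include fewer than $m$ crossings.
- Otherwise, $x_i$ is *right-exposed* if $x_{i+1},\dots,x_t$ include fewer than $m$ crossings.
- Otherwise, $x_i$ is *dark*.

The left-exposed vertices form a prefix, and the right-exposed vertices form a suffix.

Now suppose that a run $\alpha$ is an entire contour. If $c(\alpha)\ge m$, all its vertices are *dark*. If $c(\alpha)<m$, consider the closed disk that it bounds. The maximal such disks are the *hills* of $R$. Hills are pairwise disjoint and lie in the interior of $R$.

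**Legs.** Let $H_R$ be the part of $H$ in $R$ with the interiors of the hills removed. Its inner faces are cells and hills. Every vertex $v$ of $H_R$ that is not on $\partial R$ gets a *successor* among its neighbors.

1. If $v$ is exposed, its successor is the next vertex of its contour, to the left if $v$ is left-exposed and to the right otherwise.
2. If $v$ is a node, its successor is the midpoint of its tree edge.
3. Otherwise $v$ is a midpoint or a center. Its successor is a lowest node of the corresponding edge or face of $\hat G$.

**Claim 5.2.** *No successor lies in a hill or on its boundary.*

*Proof.* Let $C$ be the contour that bounds a hill. If $v$ lies on $C$, then rule 3 applies, and the successor is outside $C$ by Lemma 3.1(3).

If $v$ is strictly outside $C$, its successor is outside $C$ or on it. Rule 1 stays on another contour, and rule 3 leads to a node, so neither reaches $C$. Under rule 2, reaching $C$ would make $v$ the upper end of an edge whose midpoint is on $C$. Then $v$ would be inside $C$, a contradiction. ∎

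The *leg* of $v$ is obtained by following successors until $\partial R$ is reached. The leg of a boundary vertex is that vertex alone.

**Claim 5.3.** *Every leg is a path that ends on $\partial R$. It consists of the following four parts in this order, any of which may be missing:*

1. *a single edge;*
2. *a descending path in $H[E(T)]$ between two nodes, all of whose midpoints are dark;*
3. *a single edge;*
4. *a subpath of a contour whose inner vertices are exposed and include fewer than $m$ crossings.*

*Proof.* Once a leg reaches an exposed vertex, it follows the run in one direction to $\partial R$. This gives part 4. If the first vertex falls under rule 3, one step leads to a node, which gives part 1.

From a node, the leg descends in $T$ until it meets $\partial R$ or an exposed midpoint. This must happen, because $\rho$ is not interior to $R$. Let part 2 end at the last node on the leg, and let part 3 be the next edge if there is one.

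Each midpoint on part 2 is interior to $R$ and is not exposed. It lies on a run by Lemma 3.1(1), and outside all hills by Claim 5.2. Hence it is dark. ∎

**Split Operation.** Subdivide pieces if necessary, so that $\partial R$ has between 3 and 27 of them. Group them into three consecutive arcs, each with between one and nine pieces. Let $A_i$ be the vertex set of the $i$-th arc without its last vertex. The sets $A_1,A_2,A_3$ are nonempty and partition the vertices of $\partial R$. Give a vertex of $H_R$ color $i$ if its leg ends in $A_i$.

Some inner face $D$ of $H_R$ has vertices of all three colors. To see this, count the edges with one end of color 1 and one end of color 2. There is exactly one on $\partial R$, and every other edge lies on two inner faces. So some inner face has an odd number of them. A cycle that misses a color has an even number.

For each $i$, choose a vertex $v_i$ of color $i$ on $D$ whose leg $Q_i$ meets $D$ only in $v_i$. The last vertex of $D$ on any leg of color $i$ that starts on $D$ will do. Let $u_i\in A_i$ be the end of $Q_i$. The three legs are vertex-disjoint, because they have different colors. We buy the edges of $G$ on part 2 of each of them.

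Either $D$ is a cell with vertices $v_1,v_2,v_3$, or it is a hill and is disjoint from $\partial R$. In both cases the legs divide the rest of $R$ into three parts. With indices taken modulo 3, the $i$-th part is bounded by

- the legs $Q_i$ and $Q_{i+1}$,
- the arc of $\partial D$ between $v_i$ and $v_{i+1}$ that avoids $v_{i+2}$, and
- the arc of $\partial R$ between $u_i$ and $u_{i+1}$ that avoids $u_{i+2}$.

These paths form a cycle, unless both legs are trivial and both arcs are the same edge. In that case the part is empty. The children of $R$ are $D$ and the nonempty parts. Since $D\ne R$, there are at least two children. Each has fewer cells than $R$, so the construction terminates.

We check the form of the new boundaries. The arc of $\partial R$ lies within $A_i\cup A_{i+1}$, so it needs at most 18 pieces. Each leg needs at most four by Claim 5.3. The arc of $\partial D$ is a single edge or a subpath of a contour with fewer than $m$ crossings. The total is at most $18+4+4+1=27$. The boundary of $D$ itself needs at most three pieces.

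It remains to check the condition on $Z$ in (c). Every vertex interior to $R_0$ passes from the interior to a boundary in exactly one split. In that split, an inner vertex of a piece of type (c) is exposed or lies on a hill. In contrast, the midpoint of a bought edge is dark in its split. So no vertex is of both kinds.

**Patching Cost.** For a run $\alpha$, define
$$\varphi(\alpha)=\begin{cases}\max\{c(\alpha)-m,\,0\}&\text{if $\alpha$ is a path,}\\ c(\alpha)&\text{if $\alpha$ is an entire contour.}\end{cases}$$
Let $\Phi(R)$ be the sum of $\varphi$ over the runs of $R$. Contours are disjoint, so $\Phi(R_0)\le|X|$.

The runs of the children of $R$ arise from the runs of $R$ by deleting the vertices on the new boundaries. Deleting a vertex never increases the sum of $\varphi$. For a path this follows from
$$\max\{a-m,0\}+\max\{b-m,0\}\le\max\{a+b-m,0\}\qquad(a,b\ge0),$$
and for an entire contour it is immediate.

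Deleting a dark vertex decreases the sum by at least $m$. Indeed, a path with $c$ crossings falls into two paths with at least $m$ crossings each, so the value drops from $c-m$ to at most $c-2m$. An entire contour with $c\ge m$ crossings becomes a path, so the value drops from $c$ to at most $c-m$.

Suppose that we buy $z$ edges when splitting $R$. By Lemma 3.1(2), each leg contributes at most one of their midpoints to any contour. So at least $z/3$ different contours lose a dark vertex. Deleting one dark vertex from each of these contours first, and the remaining vertices afterwards, gives
$$\sum_{R'\text{ child of }R}\Phi(R')\le\Phi(R)-\frac{mz}{3}.$$
Summing over the hierarchy yields $|Z|\le3\Phi(R_0)/m\le3|X|/m$. This proves Theorem 5.1. ∎

### 5.2 PTAS for Planar Bisection

The *trace* of a marking on a region $R$ has two parts. The first is the subgraph $Y\cap\partial R$. The second is the cyclic word with one symbol for each edge of $\partial R$. The symbol is $*$ if the edge is starred, and otherwise it is the pair of labels on the inner and outer side of the edge.

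A trace is *light* if the subgraph has at most $81m$ components and the word changes its symbol at most $81m$ times. Every component is a subpath of $\partial R$ or the whole cycle. Hence a region has $(qN)^{O(m)}$ light traces.

**Lemma 5.4.** *For every feasible whole marking of cost $C$, there are a feasible marking of cost at most $(1+6/m)C$ and a hierarchy of simple regions on which all its traces are light.*

*Proof.* Write $Y=H[X]\cup\{\rho\}$, so that $C\ge2|X|$. Apply Theorem 5.1 to $X$, and then apply Lemma 4.1 to the resulting set $Z$. The cost grows by at most $4|Z|\le6C/m$.

Consider a piece on the boundary of a region. On a piece of type (a) or (b), the symbol is constant and $Y'$ has at most two components. For type (b) this is Lemma 4.1.

On a piece of type (c), all edges are virtual, and the only inner vertices in $Y'$ are the at most $m$ crossings. All cells around any other inner vertex have the same label. So the symbol changes only at crossings.

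In total there are at most $27(m+1)$ changes and $27(m+2)$ components. Both numbers are at most $81m$. ∎

**Theorem 5.5.** *Suppose that a feasible whole marking of cost $C$ exists. In time $(qmN)^{O(m)}(W+1)^{O(q)}$, one can find a feasible marking of cost at most $(1+6/m)C$. This holds in both variants of the Marking Problem.*

*Proof.* A *partial marking* of a region $R$ consists of labels for the cells of $R$, a subgraph $Y_R$ in $R$ without virtual edges, and a set of starred edges of $Y_R$. It also proposes an outer label for each unstarred edge of $\partial R$. It must respect the prescribed labels in $R$ and obey the rule of Definition 3.2 on every edge of $R$. In the connected variant, every component of $Y_R$ must meet $\partial R$.

Its trace is defined as above. Its cost counts only the edges that are not on $\partial R$. Its *profile* records

- the weight of each label in $R$,
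- the number of terminals of $Y_R$ that are not on $\partial R$, and
- in the connected variant, which components of $Y_R\cap\partial R$ lie in a common component of $Y_R$.

For every simple region, light trace and profile, we store the cheapest partial marking found. The table has $(qmN)^{O(m)}(W+1)^q$ entries. We process regions by increasing number of cells.

**Base Case.** If $R$ is a cell, we enumerate all its partial markings.

**Combination of Subproblems.** Otherwise, we try every split of $R$ into simple regions and every choice of one stored entry for each part. The entries are *compatible* if their traces agree wherever two boundaries meet. That is, a common vertex belongs to both subgraphs or to neither. A common edge is starred in both traces, or it has the same two labels in both, with inner and outer exchanged.

The union of compatible entries obeys the rule of Definition 3.2, because every proposed label inside $R$ is now the true label. We discard the union if its trace is not light. In the connected variant, we also discard it if one of its components misses $\partial R$. Otherwise we use it to update the table.

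These tests, and the trace, profile and cost of the union, depend only on the traces, profiles and costs of the parts. Weights add up. Edges and terminals on the new boundaries are read from the traces and counted once. Components are obtained by merging those that share a boundary vertex.

**Analysis.** Finally, we try every entry for $R_0$ together with every label for the outer cell that agrees with the proposed labels. We return the cheapest combination that is a feasible marking. Feasibility and total cost again depend only on this label and on the trace, profile and cost of the entry.

Take the marking and the hierarchy from Lemma 5.4. The restriction of this marking to any region is a partial marking. In the connected variant this holds because its subgraph is connected and contains $\rho$, which is not interior to the region.

By induction up the hierarchy, the table holds an entry with the same trace and profile as each restriction, and with no greater cost. Hence the output costs at most $(1+6/m)C$. Each step combines at most four entries, so the running time is polynomial in the size of the table. ∎

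**Proof of Theorem 1.1.** We may assume that the input graph is simple and has at least four vertices. Add edges of cost zero until it is a simple triangulation. Its dual $\Gamma$, with costs as lengths, is simple and 2-connected. Construct $G$ from $\Gamma$ as in Section 3, with an arbitrary root.

The faces of $G$ correspond to the input vertices. Put the weight of each input vertex on one inner cell of its face. Use $q$ labels, $\kappa=1$ and $k=0$, with no prescribed labels and no connectivity requirement.

A partition of perturbed cost $c$ gives a feasible whole marking of cost $2c$ with no stars. Conversely, the labels of a feasible marking define a partition with exactly the target weights. Every real edge between different labels lies in $Y$, so the perturbed cost of this partition is at most half the cost of the marking. Theorem 5.5 with $m=\lceil6/\varepsilon\rceil$ completes the proof. ∎

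## 6 Trees, Tours and Separating Walks

We may assume that the input graph is simple and has at least three vertices. Extend it to a simple triangulation $\Gamma$ by adding edges of infinite length, keeping the embedding if one is given. Guess a vertex of an optimum solution and use it as $\rho$.

We use the connected variant with $m=\lceil6/\varepsilon\rceil$. All weights and targets are zero, and the terminals are the vertices of $\Gamma$.

Given a feasible marking, call an edge of $\Gamma$ *full* if its entire subdivided path lies in $Y$. A path in $Y$ between two terminals traverses only full edges. Hence the full edges form a connected graph on the terminals in $Y$.

**Proof of Theorem 1.2.** For $k$-MST, take $q=1$ and $\kappa=1$. A tree through $\rho$ with $k$ vertices and perturbed length $c$ gives a feasible whole marking of cost $2c$, in which all edges of $Y$ are starred. Conversely, the full edges of a feasible marking contain a tree with $k$ vertices. Its perturbed length is at most half the cost of the marking.

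For $k$-TSP, take $q=2$ and $\kappa=2$. Some optimum walk uses each edge at most twice, since removing two of at least three copies of an edge preserves connectivity and parities. The edges used once form a subgraph with even degrees. So the faces can be given two labels such that exactly these edges separate different labels. Star the halves of the edges used twice. This turns a walk of perturbed length $c$ into a feasible whole marking of cost $2c$.

Conversely, consider a feasible marking. Every edge of $\Gamma$ between different labels is full. Take one copy of each such edge and two copies of every other full edge. All halves along an edge of the second kind are starred, so the total perturbed length is at most half the cost of the marking.

The label changes an even number of times around each vertex, so all degrees are even. The multigraph is also connected. Its Euler tour is a closed walk through at least $k$ vertices. In both problems, Theorem 5.5 now gives the result. ∎

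**Proof of Theorem 1.3.** Use the construction for $k$-TSP with $k=0$. Prescribe label 1 for all cells in red faces and label 2 for all cells in blue faces. In both directions of that construction, the labels change exactly across the edges that the walk uses an odd number of times. Hence separating walks and markings with the prescribed labels correspond as before, and Theorem 5.5 applies. ∎
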